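# Volume Growth and Curvature of Ricci Flows with Nonnegative Curvature

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

A family of metrics $g(t)$ on a connected manifold $\mathcal M^n$, $n\ge2$, solves the Ricci flow if $\partial_tg=-2Ric$. We call a solution *admissible* if it is complete, its curvature operator is nonnegative, and its curvature is bounded on compact time intervals. A complete metric with bounded nonnegative curvature operator is the initial value of a unique admissible solution, which continues until its curvature becomes unbounded [S1, S2, CZ]. We call this the *maximal solution*. A complete steady gradient soliton, $Ric=\nabla\nabla f$, with nonnegative curvature operator generates an admissible solution defined for all time. Write $V_t(x,r)$ for the volume of the ball $B_t(x,r)$ at time $t$.

Chu [C, Theorem 2.3] proved that the sublevel sets of $f$ have quadratic volume growth on a positively curved 3-dimensional steady soliton whose scalar curvature attains its maximum; see also [CMM, CMZ]. This applies both to the Bryant soliton and to Lai's flying wings [L1, L2]. On the latter the scalar curvature does not tend to zero, contrary to [C, Theorem 3.5], which we do not use.

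In all dimensions, Perelman [P, §11] showed that a nonflat ancient solution with bounded nonnegative curvature operator has volume growth $o(r^n)$. He deduced that a lower bound $\kappa r^n$ for the volume of a ball gives an upper bound for the curvature. Cabezas-Rivas and Wilking [CW] obtained $R\le C(n,\kappa)/t$ from initial data with unit balls of volume at least $\kappa$, and [BCW] extends this to almost nonnegative curvature. These bounds come from compactness arguments, which give no rate as $\kappa\to0$. Collapsed solutions such as the flying wings lie in exactly that regime.

In this article we find the sharp relation between volume and curvature. In section 2 we prove that an admissible solution on $[0,t]$ satisfies
$$V_t(x,r)\ge\kappa r^n\quad\Longrightarrow\quad R(x,t)\le C(n)\Big(\frac1{\kappa t}+\frac1{\kappa^2r^2}\Big),$$
where both powers of $\kappa$ are optimal (Theorem 2.2). Hence every admissible ancient solution, collapsed or not, satisfies
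$$V_t(x,r)\sqrt{R(x,t)}\le C(n)\,r^{n-1}\qquad\text{for all }x,\ t,\ r.$$

In section 3 we control the flow by the averages of the initial scalar curvature. If these decay uniformly like $r^{-\theta}$, $0<\theta\le2$, then the solution exists for all time and $R=O(t^{2/\theta-2})$. The exponent is optimal.

In section 4 we show that on $\mathbb R^3$ the estimate of section 2 is attained by *every* solution. The volumes of the initial balls determine the existence time and $\sup R(\cdot,t)+1/t$ up to universal constants (Theorem 4.2). In particular, Chu's theorem extends to all flows and has a converse: a metric on $\mathbb R^3$ with bounded nonnegative curvature flows for all time with uniformly bounded curvature if and only if its volume growth is at least quadratic.

The main idea is that large curvature at one point forces a ball around it to lose most of its volume, while Petrunin's integral bound [Pe] limits the rate of this loss. Petrunin's bound was used in [CW] to estimate existence times. That paper also introduced the approximation by doubles of convex sets which we adapt, and it characterized finite-time singularities in dimension three by linear volume growth. Estimating curvature by the decay of the volume form is a standard device for the Kähler-Ricci flow [S2, NT], where it relies on the Monge-Ampère equation. Here Perelman's reduced distance takes its place. Chan and Lee [CL] recently used the flow of [CW] to study volume growth and gap theorems under average curvature decay. The level set argument of section 4 follows the use of the Gauss-Bonnet theorem in [C].

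# 2 Volume and curvature in all dimensions

The letters $c,C$ denote positive constants depending only on $n$. On an admissible solution, distances do not increase, $\partial_t\,dv=-R\,dv$, $0\le Ric\le\frac12Rg$, and the Bishop-Gromov theorem applies. We also use the following known results.

**(A)** Hamilton's Harnack inequality [H1]. For an admissible solution on $[0,T]$ and any vector $X$,
$$\partial_tR+R/t+2\langle\nabla R,X\rangle+2Ric(X,X)\ge0.$$
Thus $tR(x,t)$ is nondecreasing in $t$. On an ancient solution $R(x,t)$ is nondecreasing.

**(B)** For $s\le t$ we have $0\le d_s-d_t\le C\int_s^t(\sup_{\mathcal M}R)^{1/2}$ ([H2, §17], [P, Lemma 8.3]).

**(C)** There is $P=P(n)$ such that $\int_{B(x,r)}R\,dv\le Pr^{n-2}$ on every complete manifold with nonnegative sectional curvature [Pe]. The set $\Omega=B_t(x,r)$ lies in $B_s(x,r)$ for $s\ge t$, so
$$\mathbf{vol}_s(\Omega)\ge\mathbf{vol}_t(\Omega)-P(s-t)r^{n-2}.\tag{2.1}$$

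**(D)** A complete noncompact manifold with $0\le\sec\le K$ has injectivity radius bounded below. If it is diffeomorphic to $\mathbb R^n$, the bound is $\pi/\sqrt K$ [Sh].

**(E)** On a complete noncompact manifold with $\sec\ge0$, the Busemann function $b(x)=\lim_{a\to\infty}(a-d(x,\gamma(a)))$ of a ray $\gamma$ is convex and 1-Lipschitz. The supremum of these functions over the rays from a fixed point has compact sublevel sets [CG].

Suppose that $b$ is convex and 1-Lipschitz at time $s$ on an admissible solution, and solve $\partial_tu=\Delta u$ with $u(s)=b$. Then $u(t)$ is smooth and convex for $t>s$ [N, §2]. The maximum principle and the usual heat kernel bounds give $|\nabla u|\le1$ and $\sup|u(t)-b|\to0$ as $t-s\to0$, at a rate depending only on the curvature bound.

## 2.1 Curvature forces loss of volume

**Lemma 2.1** *Suppose that $g$ is admissible on $[0,t+\sigma]$, where $0<\sigma\le t$. Then for all $x,y\in\mathcal M$,*
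$$R(x,t)\le\frac5\sigma\int_t^{t+\sigma}R(y,s)\,ds+\frac{13\,d_t(x,y)^2}{\sigma^2}.\tag{2.2}$$
*In particular, if $\Omega=B_t(x,\rho)$ satisfies $\mathbf{vol}_{t+\sigma}(\Omega)\ge\frac12\mathbf{vol}_t(\Omega)$, then*
$$R(x,t)\le\frac5\sigma+\frac{13\rho^2}{\sigma^2}.\tag{2.3}$$

**Proof.** Let $\tau=t+\sigma-s$ be backward time, and let $\ell$ be the reduced distance from $(y,t+\sigma)$, evaluated at time $t$. Thus
$$\ell(z)=\inf_\gamma\frac1{2\sqrt\sigma}\int_0^\sigma\sqrt\tau\,\big(R+|\dot\gamma|^2\big)\,d\tau,$$
where $\gamma$ runs from $y$ to $z$. This function is locally Lipschitz. By [P, §7], almost everywhere,
$$\sigma\big(|\nabla\ell|^2+R\big)=\ell-\frac1{\sqrt\sigma}\int_0^\sigma\tau^{3/2}H\,d\tau.$$
Here $H=\partial_tR-R/\tau-2\langle\nabla R,\dot\gamma\rangle+2Ric(\dot\gamma,\dot\gamma)$ along the minimizing curve. Since $t+\sigma-\tau\ge\tau$, (A) gives $H\ge-2R/\tau$. We obtain Perelman's gradient estimate in the form
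$$\sigma\big(|\nabla\ell|^2+R\big)\le5\ell.$$
Hence $\sigma R\le5\ell$ everywhere, and $\sqrt\ell$ is Lipschitz with constant $\sqrt5/(2\sqrt\sigma)$.

Put $F(y)=\int_t^{t+\sigma}R(y,s)\,ds$. The constant curve at $y$ shows that $\ell(y)\le F(y)/2$. Therefore
$$\sqrt{\sigma R(x,t)/5}\le\sqrt{F(y)/2}+\frac{\sqrt5\,d_t(x,y)}{2\sqrt\sigma},$$
and squaring gives (2.2).

Finally, $dv_{t+\sigma}=e^{-F}dv_t$. If $\Omega$ keeps half of its volume, then $F(y)\le\log2$ at some $y\in\Omega$. This gives (2.3). ∎

## 2.2 The curvature estimate

**Theorem 2.2** *Suppose that $g$ is admissible on $[0,t]$ and that $V_t(x,r)\ge\kappa r^n$ for some $r,\kappa>0$. Then*
$$R(x,t)\le C\Big(\frac1{\kappa t}+\frac1{\kappa^2r^2}\Big).\tag{2.4}$$

**Proof.** Lemma 2.1 requires the solution to continue beyond time $t$. We first assume that $\mathcal M$ is closed, and extend $g$ to its maximal interval $[0,T)$.

We claim that
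$$V_t(x,\rho)\ge\kappa\rho^n\quad\Longrightarrow\quad T>t+\frac{\kappa\rho^2}{2P}.\tag{2.5}$$
This is the existence time argument of [CW]. If (2.5) failed, then (2.1) would bound the total volume from below on $[0,T)$. The diameter does not increase, so all unit balls would have volume at least some $w>0$. Under such a bound, [P, Corollary 11.6(a)] gives $R(\cdot,s)\le C(w)+B(w)/s$. This contradicts the maximality of $T$.

Now set
$$\sigma=\min\Big\{t,\frac{\kappa r^2}{2P}\Big\},\qquad\rho=\sqrt{2P\sigma/\kappa}\le r.$$
The Bishop-Gromov theorem gives $V_t(x,\rho)\ge\kappa\rho^n$. By (2.5) the solution exists at time $t+\sigma$, and by (2.1) the set $B_t(x,\rho)$ keeps half of its volume until then. Since $\kappa\le C$, (2.3) yields
$$R(x,t)\le\frac5\sigma+\frac{26P}{\kappa\sigma}\le\frac C{\kappa\sigma}.$$
This proves (2.4) for closed manifolds.

A noncompact solution may become singular at spatial infinity soon after time $t$. We avoid this difficulty by approximation.

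**Lemma 2.3** *Suppose that $g$ is admissible on $[0,t]$ and $\mathcal M$ is noncompact. Then there are admissible solutions $g_i$ on closed $n$-manifolds $\mathcal N_i$, defined on $[t/2,t]$, which converge to $g$ in the pointed smooth sense.*

**Proof.** By (E) there is a smooth convex function $u$ with compact sublevel sets on $(\mathcal M,g(t/2))$. Choose a smooth, convex, nondecreasing function $\varphi_i$ on $\mathbb R$ which vanishes exactly on $(-\infty,i]$. For large $i$, let
$$\mathcal N_i=\{(y,z)\in\mathcal M\times\mathbb R:\ \varphi_i(u(y))+z^2=1\}.$$
This is a compact regular level set of a smooth convex function. By the Gauss equation its curvature operator is nonnegative. It contains an isometric copy of $\{u<i\}$, which we identify with that subset of $\mathcal M$. Let $g_i$ be the maximal solution starting from $\mathcal N_i$ at time $t/2$.

We use Perelman's pseudolocality theorem [P, Theorem 10.3]. It provides $\varepsilon,\delta>0$ with the following property. If a ball of radius $\rho$ in a closed solution has $|Rm|\le\rho^{-2}$ and at least $1-\delta$ times the Euclidean volume, then $|Rm|\le(\varepsilon\rho)^{-2}$ at its center during the next $(\varepsilon\rho)^2$ units of time.

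The metrics $g(s)$, $0\le s\le t$, are uniformly equivalent and have uniformly bounded curvature. By (D) and [CGT], their injectivity radii have a common lower bound. So we can fix $\rho>0$ such that all their balls of radius $\rho$ satisfy the two hypotheses above with room to spare.

Suppose that $g_i(s_0)\to g(s_0)$ smoothly on compact subsets of $\mathcal M$. This holds for $s_0=t/2$. By (2.5) and pseudolocality there is $\eta>0$, depending only on $n$ and $\rho$, such that $g_i$ exists on $[s_0,s_0+\eta]$ for large $i$. Moreover, on any given compact subset of $\mathcal M$, it satisfies $|Rm|\le(\varepsilon\rho)^{-2}$ during this interval once $i$ is large.

By the local derivative estimates, a subsequence converges smoothly on compact subsets of $\mathcal M\times[s_0,s_0+\eta]$. The limit starts at $g(s_0)$ and has bounded curvature, so it is complete. By [CZ] it agrees with $g$ wherever both are defined. Repeating this step finitely many times proves the lemma. ∎

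For large $i$, the ball of radius $r$ around $x$ in $(\mathcal N_i,g_i(t))$ has volume at least $\kappa r^n/2$. Apply the closed case on $[t/2,t]$ and let $i\to\infty$. This proves the theorem. ∎

## 2.3 Initial data and ancient solutions

**Corollary 2.4** *Suppose that $g$ is admissible on $[0,T)$ and $V_0(x,r)\ge\kappa r^n$. Then*
$$R(x,t)\le\frac C{\kappa t}\qquad\text{for }0<t<T,\quad t\le\frac{\kappa r^2}{2P}.$$
*If the volume bound holds at every $x$ and the solution is maximal, then $T>\kappa r^2/(2P)$.*

**Proof.** At these times (2.1) gives $V_t(x,r)\ge\kappa r^n/2$, and the second term in (2.4) is at most a multiple of the first. The last assertion follows because the resulting curvature bound is then uniform in $x$. ∎

**Corollary 2.5** *Every admissible ancient solution satisfies*
$$V_t(x,r)\sqrt{R(x,t)}\le Cr^{n-1}$$
*for all $x$, $t$ and $r>0$. In particular, a nonflat complete steady gradient soliton with nonnegative curvature operator has volume growth at most $r^{n-1}$.*

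**Proof.** Apply Theorem 2.2 with $\kappa=V_t(x,r)/r^n$ and let the initial time tend to $-\infty$. ∎

**Remark.** Let $\Sigma^2$ be Hamilton's cigar. At a tip of $\mathbb R^{n-2}\times\Sigma^2$, the volume of a large ball is comparable to $r^{n-1}$. So Corollary 2.5 and the second term in (2.4) are optimal. The optimality of the first term is shown in §4.2.

# 3 Average scalar curvature

Volume alone does not give a sharp bound for every solution in higher dimensions. For example, a product of $m$ cigars has volume growth only $r^m$ in dimension $2m$, yet its curvature stays bounded. In this section we replace (C) by the actual averages of the initial scalar curvature.

## 3.1 Propagation of the total scalar curvature

For fixed $x$ and $r$, put $w(y)=(1+d_0(x,y)/r)^{-2n}$. The Bishop-Gromov theorem gives
$$\int_{\mathcal M}w\,dv_0\le CV_0(x,r).\tag{3.1}$$
The next lemma localizes the fact that $\int R\,dv$ does not increase when $\sec\ge0$ (compare [Lo, §4]). The operator $\partial_t-\Delta-R$ is used in a similar way in [BCW].

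**Lemma 3.1** *Suppose that $g$ is admissible on $[0,t]$, that $t\le r^2$, and that $d_0-d_t\le r$ on $\mathcal M\times\mathcal M$. Then for every $s\in[0,t]$,*
$$\int_{B_0(x,10r)}R\,dv_t\le C\int_{\mathcal M}R\,w\,dv_s.$$

**Proof.** Choose a smooth $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $B_0(x,10r)$ and supported in $B_0(x,11r)$. Let $\eta$ be the bounded solution of $(\partial_s+\Delta)\eta=0$ with $\eta(t)=\varphi$.

Since $2|Ric|^2\le R^2$, the scalar curvature is a bounded subsolution of $\partial_s-\Delta-R$. The adjoint of this operator with respect to $dv_s\,ds$ is $-(\partial_s+\Delta)$. The maximum principle and the representation by the fundamental solution therefore give
$$\int R\,\varphi\,dv_t\le\int R\,\eta\,dv_s.$$

It remains to show that $\eta\le Cw$. Fix $y$ and set
$$\psi(z,s)=e^{6n^2(t-s)/r^2}\big(r^2+d_s(y,z)^2\big)^n.$$
We have $\partial_sd_s\le0$ and $\Delta d_s^2\le2n$, so $(\partial_s+\Delta)\psi\le0$ in the barrier sense. Let $m=\big(r^2+d_t(y,\operatorname{supp}\varphi)^2\big)^n$. Then $\eta\le\psi/m$ at time $t$. Since $\psi$ tends to infinity in space, the maximum principle gives the same inequality at earlier times. Taking $z=y$, we find
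$$\eta(y,s)\le Cr^{2n}/m.$$
As $d_t(y,\operatorname{supp}\varphi)\ge d_0(x,y)-12r$, the right side is at most $Cw(y)$. ∎

## 3.2 Existence time and growth of the curvature

**Theorem 3.2** *Suppose that $g_0$ is complete with bounded nonnegative curvature operator. Assume that for some $r$ and some $0<\tau\le r^2$,*
$$\frac1{V_0(x,r)}\int_{B_0(x,r)}R\,dv_0\le\frac1\tau\qquad\text{for all }x.$$
*Then the maximal solution exists on $[0,c\tau]$, and on this interval*
$$R(\cdot,t)\le\frac{Cr^2}{\tau t}.$$

**Proof.** Let $T$ be the maximal time, and let $\varepsilon=\varepsilon(n)\in(0,1)$ be small. Let $t_*$ be the supremum of those $t<\min\{T,\varepsilon\tau\}$ for which $d_0-d_t\le r$. By (B), $t_*>0$.

Cover $\mathcal M$ with bounded multiplicity by $g_0$-balls of radius $r$. On each of them $w$ varies by a bounded factor. So the hypothesis and (3.1) give $\int Rw\,dv_0\le CV_0(x,r)/\tau$. By Lemma 3.1, there is $C_1=C_1(n)$ such that
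$$\int_{B_0(x,10r)}R\,dv_t\le\frac{C_1}\tau V_0(x,r)\tag{3.2}$$
for all $x$ and $t<t_*$. We require $4C_1\varepsilon\le1$. Integrating (3.2) in time gives
$$V_t(x,r)\ge\mathbf{vol}_t(B_0(x,r))\ge\tfrac12V_0(x,r).\tag{3.3}$$

For $0<t<t_*$, put
$$\sigma=\tfrac12\min\{t,t_*-t\},\qquad\rho=r\,(4C_1\sigma/\tau)^{1/n}\le r.$$
By (3.3) and the Bishop-Gromov theorem, $\Omega=B_t(x,\rho)$ has volume at least $2C_1\sigma V_0(x,r)/\tau$ at time $t$. It lies in $B_0(x,2r)$, so by (3.2) it loses at most half of this amount during $[t,t+\sigma]$. Lemma 2.1 now gives
$$\sqrt{R(x,t)}\le C\big(\sigma^{-1/2}+r\,\tau^{-1/n}\sigma^{1/n-1}\big).\tag{3.4}$$

The right side is integrable at both ends of $(0,t_*)$. Thus (B) implies, for $t<t_*$,
$$d_0-d_t\le C\big(\sqrt{t_*}+r\,(t_*/\tau)^{1/n}\big)\le C\varepsilon^{1/n}r.$$
Fix $\varepsilon$ so that this is at most $r/2$. By (B) and the definition of $t_*$, we must then have $t_*=\min\{T,\varepsilon\tau\}$.

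We have $\inf_xV_0(x,r)>0$, by compactness or by (D). If $T\le\varepsilon\tau$, then (3.3) and Theorem 2.2 bound the curvature on $[T/2,T)$, which is impossible. Hence $t_*=\varepsilon\tau$.

At $t=\varepsilon\tau/2$, (3.4) gives $R\le Cr^2/\tau^2$. The estimate at earlier times follows from the monotonicity of $tR$. ∎

**Corollary 3.3** *Suppose that $g_0$ is complete with bounded nonnegative curvature operator, and that the average of $R$ over every ball of radius $r\ge1$ is at most $Ar^{-\theta}$, where $A\ge1$ and $0<\theta\le2$. Then the maximal solution exists for all time, and*
$$R(\cdot,t)\le C\,(At/c)^{2/\theta}\,t^{-2}\qquad\text{for }t\ge1.$$
*In particular, the curvature stays bounded if $\theta\ge1$.*

**Proof.** Apply Theorem 3.2 with $\tau=r^\theta/A$, choosing $r$ so that $c\tau=t$. ∎

On a steady gradient soliton with $Ric\ge0$, the averages of $R$ decay at least linearly [D, Lemma 4.3]. For admissible ancient solutions, faster uniform decay is impossible.

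**Corollary 3.4** *Suppose that $g$ is a nonflat admissible ancient solution, and let $K=\sup R(\cdot,t)$. Then for $r\ge CK^{-1/2}$,*
$$\sup_x\frac1{V_t(x,r)}\int_{B_t(x,r)}R\,dv_t\ge\frac{c\sqrt K}r.$$

**Proof.** Denote the left side by $k$, and let $\tau=\min\{1/k,r^2\}$. By Theorem 3.2 the solution extends to time $t+c\tau$, where $R\le Cr^2/\tau^2$. Since $R$ is nondecreasing in time,
$$\sqrt K\le C\max\{rk,1/r\}.$$
For $r\sqrt K$ large, the maximum must be $rk$. ∎

# 4 Three-dimensional solutions

Throughout this section $\mathcal M$ is diffeomorphic to $\mathbb R^3$, where nonnegativity of the curvature operator is the same as $\sec\ge0$. We prove a converse to Corollary 2.4. The level sets of a smoothed Busemann function play the part that the level sets of the Ricci potential play in [C].

## 4.1 Level sets of convex functions

For a function $u$, let $\mathcal S_\lambda=\{u=\lambda\}$ and $\mathcal R_\lambda=\{u\le\lambda\}$, and let $\mathcal A_\lambda$ be the area of $\mathcal S_\lambda$. We consider smooth convex functions with $|\nabla u|\le1$ which satisfy the following condition, for a given $r>0$:
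$$\text{for all }z\text{ and }a\ge0\text{ there is }z'\text{ with }d(z,z')\le a\text{ and }u(z')\ge u(z)+a-r/2.\tag{4.1}$$
A Busemann function increases at unit speed along a ray from each point. By (E), evolving a Busemann function of $g(s)$ for a short time therefore produces such a function at any time $t>s$ close enough to $s$.

**Lemma 4.1** *Suppose that $(\mathcal M,g)$ is complete with $\sec\ge0$ and $R\le K$, and that $r\ge K^{-1/2}$. Let $u$ be as above, with $u(y)=0$. Then one of the following holds.*

*(1) $V(y,8r)\ge cr^2K^{-1/2}$.*

*(2) For $0<\lambda\le r$, the set $\mathcal R_\lambda$ is compact and $\mathcal S_\lambda\subset B(y,8r)$. Moreover, $\int_{B(y,8r)}R\,dv\ge\pi r$.*

**Proof.** A critical point of a convex function is a minimum, so every $\lambda>0$ is a regular value. For $\lambda\in[r,2r]$, condition (4.1) shows that some component $\mathcal S'_\lambda$ of $\mathcal S_\lambda$ meets $B(y,3r)$.

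**Case (i): no $\mathcal S'_\lambda$ is contained in $B(y,5r)$.** By connectedness, the image of $\overline B(y,5r)$ under the map $(u,d(y,\cdot))$ contains $[r,2r]\times[3r,5r]$.

Take a maximal $2K^{-1/2}$-separated subset of $\overline B(y,5r)$, with $q$ elements. Both components of the map are 1-Lipschitz, so the rectangle is covered by $q$ squares of side $4K^{-1/2}$. Hence $q\ge r^2K/8$. The balls of radius $K^{-1/2}$ around these points are disjoint, and by (D) each has volume at least $cK^{-3/2}$. This gives (1).

**Case (ii): $\mathcal S'_\mu\subset B(y,5r)$ for some $\mu\in[r,2r]$.** The closed surface $\mathcal S'_\mu$ bounds a compact domain $W$. Since $u$ is subharmonic, $u\le\mu$ on $W$. Thus $W$ is open and closed in the connected set $\mathcal R_\mu$. It follows that $\mathcal R_\mu=W$ and $\mathcal S_\mu=\mathcal S'_\mu$.

For $0<\lambda\le r$, the set $\mathcal R_\lambda$ is therefore compact. By (4.1), each point of $\mathcal S_\lambda$ is within distance $3r$ of $\mathcal S_\mu$, so $\mathcal S_\lambda\subset B(y,8r)$.

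Along the flow of $-\nabla u$, the distance to $y$ does not increase while $u>0$, and $|\nabla u|\ge u/d(y,\cdot)$. So this flow deformation retracts $\mathcal M$ onto $\mathcal R_\lambda$. Consequently $\chi(\mathcal S_\lambda)=2\chi(\mathcal R_\lambda)=2$.

Let $N$, $II$, $H$ and $\mathcal K$ be the outward normal, second fundamental form, mean curvature and Gauss curvature of $\mathcal S_\lambda$. Convexity gives $H\ge0$ and $\mathcal K\ge0$. Put $h(\lambda)=\int_{\mathcal S_\lambda}H$. The level sets move with normal speed $1/|\nabla u|\ge1$. By the variation formula for $H$, the Gauss equation and the Gauss-Bonnet theorem,
$$h'(\lambda)=\int_{\mathcal S_\lambda}\frac{H^2-|II|^2-Ric(N,N)}{|\nabla u|}=\int_{\mathcal S_\lambda}\frac{2\mathcal K-R+Ric(N,N)}{|\nabla u|}\ge8\pi-\int_{\mathcal S_\lambda}\frac R{|\nabla u|}.$$

If (2) fails, then $\int_{B(y,8r)}R\,dv<\pi r$. Integrating from $r/4$ and using the coarea formula, we get $h(\lambda)\ge\pi r$ for $\lambda\in[r/2,r]$. Since $d\mathcal A_\lambda/d\lambda\ge h(\lambda)$, this implies $\mathcal A_\lambda\ge\pi r(\lambda-r/2)$ on the same interval. Hence
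$$V(y,8r)\ge\int_{r/2}^r\mathcal A_\lambda\,d\lambda\ge\frac{\pi r^3}8\ge\frac\pi8r^2K^{-1/2},$$
and (1) holds. ∎

## 4.2 The initial volumes determine the curvature

Given an initial metric $g_0$, define
$$v(r)=\inf_xV_0(x,r),\qquad\bar r(t)=\inf\{r>0:\ v(r)\ge tr\},$$
with $\inf\emptyset=\infty$.

**Theorem 4.2** *Suppose that $g_0$ is a complete metric on $\mathbb R^3$ with bounded nonnegative sectional curvature, and let $g(t)$, $0\le t<T$, be the maximal solution. There are universal constants $c,C$ such that*
$$c\,\sup_r\frac{v(r)}r\le T\le C\,\sup_r\frac{v(r)}r$$
*and, for $0<t<T$,*
$$c\,\frac{\bar r(ct)^2}{t^2}\le\sup_{\mathcal M}R(\cdot,t)+\frac1t\le C\,\frac{\bar r(Ct)^2}{t^2}.$$

**Proof.** Suppose that $v(r)\ge2Ptr$. Corollary 2.4 with $\kappa=2Pt/r^2$ gives $T>t$ and $R(\cdot,t)\le Cr^2/t^2$. Also $1/t\le Cr^2/t^2$, because $\kappa\le4\pi/3$. This proves the lower bound for $T$ and the upper bound for the curvature. The other two inequalities are consequences of the following claim.

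**Claim.** *There is a universal $\Lambda\ge1$ such that, if $0<t<T$ and $K\ge\sup R(\cdot,t)+1/t$, then*
$$v(r)\ge c\,t\,r\qquad\text{for }r=\Lambda t\sqrt K.\tag{4.2}$$

By (A), $R(\cdot,s)\le Kt/s$ for $s\le t$. By (B), we can choose $\Lambda$ so that $d_0-d_t\le r$. Since $tK\ge1$, we also have $r^2\ge t$ and $r\ge K^{-1/2}$.

Fix $y$. Apply Lemma 4.1 to $g(t)$, with $u$ obtained from a Busemann function at a slightly earlier time. Note that $B_t(y,8r)\subset B_0(y,9r)$.

If (1) holds, then
$$V_0(y,9r)\ge V_t(y,8r)\ge cr^2K^{-1/2}\ge c\,t\,r,$$
and the Bishop-Gromov theorem gives $V_0(y,r)\ge c\,t\,r$.

If (2) holds, Lemma 3.1, with $w$ centered at $y$, gives $\pi r\le C\int Rw\,dv_s$ for every $s\in[0,t]$. Integrate in $s$, and use $R\,dv_s=-\partial_s\,dv_s$ and (3.1). We get
$$\pi r\,t\le C\int w\,dv_0\le CV_0(y,r).$$
This proves the claim and the theorem. ∎

**Remark.** (1) Let $g_0$ be the product of a line with a smoothed convex cone of small angle $2\pi\kappa$. Then $v(r)$ is comparable to $\kappa r^3$ for large $r$. By (2.1) and the Bishop-Gromov theorem, $V_t(x,r)\ge c\kappa r^3$ for all $x,t,r$. Theorem 4.2 gives $\sup R(\cdot,t)\ge c/(\kappa t)$ for large $t$. Adding or removing flat factors shows that the first term in (2.4) is optimal in every dimension.

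(2) For $0<\theta<2$, take $g_0=ds^2+a(s)^2g_{\mathbb S^2}$, with $a$ concave and proportional to $s^{\theta/2}$ for large $s$. Then $v(r)$ is comparable to $r^{1+\theta}$ for large $r$. By (C), the averages of $R$ are $O(r^{-\theta})$. By Theorem 4.2, $\sup R(\cdot,t)$ is comparable to $t^{2/\theta-2}$ for large $t$. Taking products with $\mathbb R^{n-3}$, we see that the exponent in Corollary 3.3 is optimal for $n\ge3$.

## 4.3 Quadratic volume growth

To decide whether the curvature stays bounded, it is enough to know the volume growth at a single point.

**Theorem 4.3** *Under the hypothesis of Theorem 4.2, fix $p\in\mathcal M$. The maximal solution exists for all $t\ge0$ with uniformly bounded curvature if and only if*
$$\liminf_{r\to\infty}\frac{V_0(p,r)}{r^2}>0.$$

**Proof.** If the solution exists for all time and the curvature is uniformly bounded, we can use a single $K$ in (4.2) for all $t\ge1$. This gives $v(r)\ge cr^2K^{-1/2}$ for all large $r$.

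Conversely, assume that the lower limit is positive. It suffices to prove that $\liminf v(r)/r^2>0$. Indeed, then $\bar r(t)=O(t)$, and Theorem 4.2 gives the conclusion.

By (E), fix $t_0>0$ such that each Busemann function of $g_0$ differs by at most $1/4$ from its evolution at time $t_0$. The metrics $g_0$ and $g(t_0)$ are uniformly equivalent, so we may measure all volumes with $g(t_0)$. In particular, there is $\alpha>0$ with $V(p,L)\ge\alpha L^2$ for all $L\ge1$. Put $K=\sup R(\cdot,t_0)+1$.

The supremum of the Busemann functions of the $g_0$-rays from $p$ is bounded below. So there is $\beta\ge1$ with the following property: for each $y$, one of these functions evolves to a function $u$ which, after we subtract the constant $u(y)$, satisfies $u(y)=0$ and $u(p)\le\beta$.

Let $r\ge4\beta$ and apply Lemma 4.1. If (1) holds, we have the required bound at $y$. Suppose that (2) holds. For $\lambda\in[r/2,r]$ put
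$$L=\lambda-u(p)\ge r/4.$$
Since $|\nabla u|\le1$, the ball $B(p,L)$ lies in $\mathcal R_\lambda$. By (4.1), each of its points is within distance $2L+r/2\le4L$ of $\mathcal S_\lambda$.

The boundary of $\mathcal R_\lambda$ is convex and $Ric\ge0$. So by the Heintze-Karcher inequality [HK], the inner collar of width $4L$ has volume at most $4L\mathcal A_\lambda$. Hence $\alpha L^2\le4L\mathcal A_\lambda$, which gives $\mathcal A_\lambda\ge\alpha r/16$. Therefore
$$V(y,8r)\ge\int_{r/2}^r\mathcal A_\lambda\,d\lambda\ge\frac{\alpha r^2}{32}.$$
In both cases the bound is independent of $y$, and the theorem follows. ∎

We finish with a form of [C, Theorem 2.3] which has universal constants and needs neither a soliton structure nor a maximum point of $R$.

**Corollary 4.4** *Suppose that $g(t)$, $t\in\mathbb R$, is an admissible solution on $\mathbb R^3$ with $0<R\le1$. Then for all $x$, $t$ and $r\ge C$,*
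$$c\,r^2\le V_t(x,r)\le\frac{C\,r^2}{\sqrt{R(x,t)}}.$$

**Proof.** The upper bound is Corollary 2.5. For the lower bound, regard $g(t)$ as the initial metric and apply (4.2) with $K=2$ at all elapsed times at least $1$. ∎

**Remark.** The two-sided estimate is proved here only on $\mathbb R^3$. For $n\ge4$ we do not know whether Theorem 3.2 has a converse. In particular, we do not know whether a uniform curvature bound for all time forces the averages of the initial scalar curvature to decay linearly.
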